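\documentclass[reqno]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Repulsion of type II vortices]{Repulsion at all distances and symmetry of type II Ginzburg--Landau vortices near critical coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the magnetic Ginzburg--Landau energy on $\R^2$ with coupling $\lambda$ slightly above the self-dual value $1$. To first order in $\lambda-1$, the interaction of $N$ vortices is the integral of $(1-|\phi|^2)^2$ over the self-dual solution with the given zeros. We prove that this potential strictly decreases under dilation of the zeros, for every $N$ and every configuration, unless all the zeros coincide. The same holds for every strictly convex functional of the magnetic field. We deduce that, for $\lambda>1$ close to $1$, every critical point of degree $N$ whose energy stays below the threshold for creating a vortex--antivortex pair is rotationally symmetric. No minimality or stability is assumed.
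\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Setting of the problem}
For $\phi:\R^2\to\mathbb C$ and $A:\R^2\to\R^2$, put
\[
D=\nabla-iA,\qquad B=\partial_1A_2-\partial_2A_1,\qquad w=1-|\phi|^2 .
\]
The magnetic Ginzburg--Landau, or abelian Higgs, energy with coupling $\lambda>0$ is
\[
E_\lambda(\phi,A)=\frac12\int_{\R^2}\Big(|D\phi|^2+B^2+\frac\lambda4w^2\Big)dx .
\]
By a \emph{solution} we mean a finite-energy solution of its Euler--Lagrange equations
\begin{equation}\label{GL}\tag{GL}
-(D_1^2+D_2^2)\phi=\frac\lambda2w\phi,\qquad (\partial_2B,-\partial_1B)=\Im(\bar\phi D\phi).
\end{equation}
A solution is smooth in a suitable gauge and satisfies $|\phi|\le1$. The quantities $w,B,D\phi$ and their derivatives decay exponentially \cite{JT}. The \emph{degree} $N=\frac1{2\pi}\int B$ is the winding number of $\phi$ at infinity. The range $\lambda>1$ is called type II.

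\subsection{Forces between vortices}
At $\lambda=1$, vortices can be placed at arbitrary points $z=(z_1,\dots,z_N)$ at no cost in energy. If $w_z$ belongs to the corresponding solution, then that solution has
\[
E_\lambda=\pi N+\frac{\lambda-1}{8}V(z),\qquad V(z)=\int_{\R^2}w_z^2\,dx .
\]
Stuart \cite{St} showed that this potential governs the slow motion of vortices for $\lambda$ near $1$.

Type II vortices are expected to repel at every distance. They should therefore be unable to rest in equilibrium unless they all coincide. For two vortices this is supported by the computations of Jacobs and Rebbi \cite{JR} and Shah \cite{Sh}. As far as we know, the monotonicity of $V$ has not been proved even for $N=2$. For larger $N$ the potential is not a sum of pair interactions. The same expectation lies behind the conjecture of Jaffe and Taubes that, for $\lambda>1$, stable solutions have degree $0$ or $\pm1$ and are symmetric; see \cite{JT,R}.

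\subsection{Main result}
\begin{definition}
A solution is a \emph{symmetric $N$-vortex} if, after a translation and a gauge transformation, $\phi=f(r)e^{iN\theta}$ and $A=\alpha(r)\nabla\theta$ with $f,\alpha$ real.
\end{definition}

We use the following description of the self-dual case.

\begin{theorem}[Known results; \cite{T1,T2,JT}]\label{known}
Let $\lambda=1$.
\begin{enumerate}
\item A solution of degree $N$ has energy $\pi|N|$. If $N\ge0$, it satisfies $(D_1+iD_2)\phi=0$ and $B=w/2$.
\item Solutions of degree $N\geq1$ correspond bijectively, up to gauge, to the unordered $N$-tuples $z$ of their zeros. The function $w=w_z$ is real analytic, and $v=-\log|\phi|^2>0$ is the unique decaying solution of
\begin{equation}\label{taubes}
-\Delta v+\beta(v)=4\pi\sum_{j=1}^N\delta_{z_j},\qquad w=\beta(v):=1-e^{-v}.
\end{equation}
Near a zero $z_j$ of multiplicity $n$, $\phi$ is the complex power $(x-z_j)^n$ times a smooth nonvanishing function.
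\end{enumerate}
\end{theorem}

Our first theorem establishes the repulsion at all distances.

\begin{theorem}\label{main1}
Let $\Phi\in C^2([0,1])$ satisfy $\Phi(0)=0$ and $\Phi''>0$. If $z_1,\dots,z_N\in\R^2$ are not all equal, then
\[
\frac{d}{d\ell}\int_{\R^2}\Phi(w_{\ell z})\,dx<0\qquad\text{for every }\ell>0 .
\]
In particular, the two-vortex potential is a strictly decreasing function of the separation, and for every $N$ the only critical points of $V$ on the moduli space are the coincident configurations.
\end{theorem}

Our second theorem concerns the full equations.

\begin{theorem}\label{main2}
Let $N\ge1$ and $E_0<\pi(N+2)$. There exists $\delta>0$ such that, for $1<\lambda<1+\delta$, every solution of \eqref{GL} of degree $N$ with $E_\lambda\le E_0$ is a symmetric $N$-vortex.
\end{theorem}

\begin{remark}
The number $\pi(N+2)$ is the self-dual energy of $N+1$ vortices and one distant antivortex. The energy bound serves to exclude antivortices. Nonsymmetric solutions of \eqref{GL} do exist; see Ting and Wei \cite{TW}.
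\end{remark}

\begin{remark}
The symmetric $N$-vortex is unique \cite{M1}, and it is unstable when $\lambda>1$ and $N\ge2$ \cite{GS}. Hence the conjecture of Jaffe and Taubes holds in the range of Theorem \ref{main2}. Our $\delta$ is not explicit, and we make no claim for general $\lambda>1$.
\end{remark}

\subsection{Main difficulties and strategy}
The total flux is independent of the positions, so no pointwise monotonicity of $w$ is available. Moreover, $V$ is not the energy whose Euler--Lagrange equation is \eqref{taubes}. Any estimate of its derivative must become sharp for well-separated symmetric vortices of arbitrary, unequal degrees.

We reduce Theorem \ref{main1} to a pointwise inequality on the boundary of each set $K=\{w>c\}$. It bounds the product of $|\nabla v|$ and the gradient of the torsion function of $K$ by the solution $\psi$ of a truncated linearized equation. To prove it, we let $K$ grow by a Hele-Shaw flow in a medium of density $\psi$, and show that the front never overtakes the level sets of $v$. The main tool is a sharp Hamilton--Jacobi inequality for the pressure. We derive it for a porous medium approximation, so no regularity of the free boundary is needed.

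For Theorem \ref{main2} we let $\lambda\downarrow1$. Pairing the forces on distant clusters with their positions shows that there is only one cluster. The virial identity and Theorem \ref{main1} force its zeros to coincide in the limit. A nondegeneracy argument then gives exact symmetry.

\subsection{Previous results}
The intervortex force was computed formally at long range by Speight \cite{Sp}, and at short range, with numerical input, by Speight and Winyard \cite{SW}. Gustafson and Sigal \cite{GS} determined the stability of symmetric vortices. Minimizers were studied by Rivi\`ere \cite{R} for large $\lambda$ and by Wei and Wu \cite{WW} for $\lambda$ slightly above $1$. Murakami \cite{M2} recently proved that the degree-one minimizer is symmetric for all $\lambda$. These results do not exclude local minima or saddle points with vortices at intermediate distances. In Thomas--Fermi theory, whose equation resembles \eqref{taubes}, Benguria and Lieb \cite{BL} proved that the variational energy decreases under dilation.

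Several of our tools have earlier sources. The porous medium approximation of Hele-Shaw growth is that of Perthame, Quir\'os and V\'azquez \cite{PQV}. Hamilton--Jacobi inequalities for the pressure go back to Aronson and B\'enilan \cite{AB}. Their use in barrier arguments for Hele-Shaw flow is due to Collins, Jacobs and Kim \cite{CJK}; see also \cite{CKM}. Our inequality contains two additional terms, which come from the square root of Weinberger's $P$-function \cite{W} and from a superharmonic weight. Pairing forces with positions is the classical virial argument; compare \cite[Section 4]{I} for exponentially interacting solitons.

\subsection{Notation}
The letters $c,C$ denote positive constants that may vary, except that $c$ is a level of $w$ in Sections \ref{prelim} and \ref{mono}. We write $X\sim Y$ if $cY\le X\le CY$. For a smooth bounded open set $K$ with outer normal $\nu$, the torsion function $T_K$ solves $-\Delta T_K=1$ in $K$ and vanishes outside $K$. We put $g_K=-\partial_\nu T_K>0$ on $\partial K$. Finally, $D_\pm=D_1\pm iD_2$ and $\partial_\pm=\partial_1\pm i\partial_2$.

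\section{Preliminaries}\label{prelim}
Fix $z$ and let $v,w$ be as in \eqref{taubes}.

\subsection{The linearized operators}
For $0<c\le1$ define
\[
K_c=\{w>c\},\qquad L_c=-\Delta+(1-w)\one_{\{w\le c\}},\qquad \psi_c=L_c^{-1}\min(w,c).
\]
The potential of $L_c$ is nonnegative and tends to $1$ at infinity. Hence $L_c:H^2\to L^2$ is invertible, and its inverse preserves positivity and exponential decay. The level sets of $w$ are null and $H^2\subset L^\infty$, so $L_c^{-1}:L^2\to H^2$ is norm continuous in $c$. We write $L=L_1=-\Delta+1-w$ and $\psi=\psi_1$, so that $L\psi=w$.

\subsection{The derivative under dilation}
Since $\int w_z=4\pi N$ for all $z$, we may subtract a linear function from $\Phi$ and assume $\Phi'(0)=0$.

\begin{lemma}\label{derivative}
With $J(c)=\int_{K_c}\big((1-w)\psi-(w-c)\big)dx$, we have
\begin{equation}\label{der}
\frac{d}{d\ell}\Big|_{\ell=1}\int\Phi(w_{\ell z})
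=2\int\big(\Phi(w)-\Phi'(w)(1-w)\psi\big)=-2\int_0^1\Phi''(c)J(c)\,dc .
\end{equation}
\end{lemma}

\begin{proof}
The function $f_\ell(x)=v_{\ell z}(\ell x)-v(x)$ solves $\Delta f_\ell=\ell^2\beta(v+f_\ell)-\beta(v)$. By the implicit function theorem and uniqueness, it is a $C^1$ curve in $H^2$ near $\ell=1$, with derivative $-2\psi$ at $\ell=1$. Differentiating $\int\Phi(w_{\ell z})=\ell^2\int\Phi(\beta(v+f_\ell))$ gives the first equality. The second follows from Taylor's formula and Fubini's theorem.
\end{proof}

\section{A boundary inequality for the torsion function}\label{key}
In this section $v$ and $\psi$ denote general functions.

\begin{proposition}\label{boundary}
Let $K\subset\R^2$ be a smooth bounded open set and $\tau,\sigma>0$. Let $v,\psi$ be positive continuous functions that are constant outside a ball. Suppose that $v=\tau$ on $\overline K$, that $v$ is smooth on $\R^2\setminus K$, that $\psi$ is smooth outside $\overline K$, and that $\Delta\psi\in L^\infty$. Assume
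\begin{align}
\Delta v&\le\beta(v)&&\text{outside }\overline K,\label{hv}\\
-\Delta\psi+(1-\beta(v))\one_{\R^2\setminus K}\,\psi&\ge\beta(v)+\sigma&&\text{a.e. in }\R^2.\label{hpsi}
\end{align}
Then $-g_K\,\partial_\nu v\le\psi$ on $\partial K$, where $\partial_\nu v$ is the exterior derivative.
\end{proposition}

Let $\psi_-=\min\psi$. We regard $v$ and $\psi$ as functions on a fixed, sufficiently large square torus $\T$.

\subsection{The auxiliary flow}
For large integers $m$, let $p=p_m$ solve
\begin{equation}\label{pme}
\psi\,\partial_tp=|\nabla p|^2+mp(\Delta p+1)\qquad\text{on }[0,\tau]\times\T .
\end{equation}
The initial value is $e^{-m^2}$ plus the mollification of $T_K$ at scale $1/m$. It satisfies $\Delta p(0)+1\ge0$. By comparison, $\min p(0)\le p\le e^{mt/\psi_-}\max p(0)$, so the equation is uniformly parabolic for fixed $m$. Since $\psi\in C^{1,1/2}$, there is a classical solution, and $\nabla p$ and $\partial_tp$ are $C^2$ in $x$ and $C^1$ in $t$ for $t>0$ \cite{LSU}. Put
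\[
q=\partial_tp,\qquad Z=m(\Delta p+1),\qquad \rho=p^{1/m},\qquad j=\frac{m}{m+1}\rho p,
\]
and let $\mathcal L=\psi\partial_t-2\nabla p\cdot\nabla-mp\Delta$. From \eqref{pme} we obtain
\begin{gather}
\mathcal Lq=Zq,\qquad \mathcal L\nabla p=Z\nabla p-q\nabla\psi,\qquad \mathcal Lp=mp-|\nabla p|^2,\label{lin}\\
\psi\,\partial_t\rho=\Delta j+\rho.\label{mass}
\end{gather}
As $q(0)\ge0$, we have $q\ge0$.

We also have $p\le C$ uniformly in $m$. Indeed, $\rho(0)\to\one_K$ boundedly a.e., and \eqref{mass} gives $\int\psi\rho(t)\le e^{\tau/\psi_-}\int\psi\rho(0)$. Since $\T$ is large, $\rho\le1$, and hence $j\le1$, on at least half of $\T$. Moreover $-\Delta j\le\rho\le C(1+j^{1/2})$. Testing with $j$ and using Poincar\'e's inequality bounds $j(t)$ in $H^1$. The local maximum principle then bounds it in $L^\infty$. In particular, $\rho\le1+o(1)$ and $j-p\to0$ uniformly.

The function $u_m=\int_0^tj\,dt'$ has bounded time derivative and satisfies
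\begin{equation}\label{um}
\Delta u_m=\psi\big(\rho(t)-\rho(0)\big)-\int_0^t\rho\,dt'.
\end{equation}
Along a subsequence, $u_m$ therefore converges uniformly to some $u\ge0$, nondecreasing in $t$. Define the arrival time
\[
a(x)=\min\Big(\big\{t:(t,x)\in\overline{\{u>0\}}\big\}\cup\{\tau\}\Big).
\]
It is lower semicontinuous. It vanishes on $\overline K$, because $u\ge tT_K$.

\begin{lemma}\label{limit}
After passing to a further subsequence, the following statements hold.
\begin{enumerate}
\item $p_m(t,x)\to0$ whenever $t<a(x)$. For a.e. $x$, also $\rho_m(t,x)\to0$ for all $t<a(x)$.
\item $\Delta u(t)\ge\psi-(t-a)_+$ in the open set $\{u(t)>0\}\setminus\overline K$.
\item Let $0\le t_0<\tau$. If $a\ge t_0$ near a point $x_0\notin\overline K$, then $a(x_0)>t_0$. In particular, $a>0$ outside $\overline K$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose $a>t'>0$ on a closed ball $O$. Then $u(t')=0$ on $O$, and for $t<t'$ monotonicity gives $j(t)\le u_m(t')/(t'-t)\to0$ there. Testing \eqref{um} with $0\le\chi\in C_c^\infty(O)$ gives $\int\chi\psi\rho(t)\le o(1)+\int_0^t\int\chi\rho$ for $t\le t'$. Hence $\int\chi\rho(t')\to0$ by Gronwall's lemma. We conclude by a diagonal argument over countably many pairs $(O,t')$.

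(2) On this set $j(t)\ge u_m(t)/t$ has a positive lower limit. Thus $\rho(t)\to1$, while $\rho(0)\to0$. Now use \eqref{um}, (1) and Fatou's lemma.

(3) Take a small ball $O$ centered at $x_0$, and then $\delta>0$ small. In $O$ we have $u(t_0+\delta)\le C\delta$, and $\Delta u(t_0+\delta)\ge\psi_-/2$ where $u(t_0+\delta)>0$. For $x_1$ in the concentric half ball, $u(t_0+\delta,x)-\psi_-|x-x_1|^2/8$ is subharmonic where positive, and is negative on $\partial O$. Hence $u(t_0+\delta,x_1)=0$, and so $a(x_0)\ge t_0+\delta$.
\end{proof}

\subsection{A superharmonic weight}
Fix $\Lambda>1$ and define
\[
\mu=\min_\T(\Lambda a+v)\in(0,\tau],\qquad t_1=\frac\mu\Lambda,\qquad b(t)=\beta(\mu-\Lambda t)\quad(0\le t\le t_1).
\]
Our goal is to show that $\mu=\tau$. We have $0\le b<1$ and $b'=-\Lambda(1-b)$. The definition of $\mu$ gives
\begin{equation}\label{bw}
b(t)\le\beta(v(x))\qquad\text{for }a(x)\le t\le t_1 .
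\end{equation}

\begin{lemma}\label{weight}
There are smooth functions $\psi_m\to\psi$ in $C^1(\T)$ such that, for large $m$,
\[
G=\psi_m-bj+\int_0^tb'j\,dt'
\]
satisfies the following on $[0,t_1]\times\T$:
\begin{enumerate}
\item $\Delta G\le C$ everywhere, and $\Delta G<0$ where $p\ge1/m$;
\item $\max(\psi_-/2,\ \psi_m-p)\le G\le\psi_m-bj$;
\item $\partial_tG=-b\rho q$ and $\nabla G=-b\rho\nabla p+O(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $k=b+\psi b'=b-\Lambda\psi(1-b)$. By \eqref{mass} and an integration by parts in time,
\begin{equation}\label{lapG}
-\Delta G=-\Delta\psi_m+b\psi\,\partial_t\rho-I_m,\qquad I_m(t,x)=b(0)\rho(0,x)+\int_0^tk\,\partial_t\rho\,dt'.
\end{equation}
The functions $I_m$ are uniformly bounded. Let $f_m(x)$ be the maximum of $I_m(t,x)$ over the times $t\le t_1$ with $p(t,x)\ge1/m$, or $-\infty$ if there are none. Then $f_m$ is upper semicontinuous. We claim that
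\begin{equation}\label{fm}
\limsup_{m\to\infty}f_m\le-\Delta\psi-\sigma\qquad\text{a.e.}
\end{equation}
For $x\in K$ we have $\rho\to1$ uniformly in $t$. Thus $I_m\to b(0)\le\beta(\tau)$, and \eqref{hpsi} applies.

For a.e. $x\notin\overline K$ we have $\rho(0,x)\to0$. When $p(t,x)\ge1/m$, the positive measure $\partial_t\rho\,dt'$ on $[0,t]$ therefore has mass $1+o(1)$. By Lemma \ref{limit}(1), its mass on any compact subset of $[0,a(x))$ tends to zero. On $[a(x),t_1]$, \eqref{bw} and \eqref{hpsi} give
\[
k\le\beta(v)-\psi(1-\beta(v))\le-\Delta\psi-\sigma .
\]
Since $k$ is continuous in $t$, \eqref{fm} follows.

Take the maximum of $f_m+\sigma$ and the mollification of $-\Delta\psi$ at scale $1/m$. These functions are uniformly bounded and upper semicontinuous, and they converge to $-\Delta\psi$ in $L^4$. They therefore have smooth majorants $F_m\to-\Delta\psi$ in $L^4$. The mean $\bar F_m$ tends to zero. Define $\psi_m$ by $-\Delta\psi_m=F_m-\bar F_m$ and $\int\psi_m=\int\psi$. Then $\psi_m\to\psi$ in $W^{2,4}\subset C^1$, and (1) follows from \eqref{lapG}.

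Since $j$ is nondecreasing in $t$, we have $\psi_m-b(0)j\le G\le\psi_m-bj$. By (1), the minimum of $G(t)$ is attained where $p<1/m$. This proves (2). Finally, $\int_0^tb'j$ has bounded Laplacian by \eqref{mass}, and hence bounded gradient. This gives (3).
\end{proof}

\subsection{A Hamilton--Jacobi inequality}

\begin{lemma}\label{HJ}
Let $0<\eps<1$ and put
\[
\vartheta=1-\eps,\qquad R=(|\nabla p|^2+\vartheta p)^{1/2},\qquad H=G+\frac\eps t .
\]
If $m$ is large, depending on $\eps$, then for all $\ell\in[\eps,1/\eps]$,
\[
\Psi:=q+\ell^2H-2\ell R>0\qquad\text{on }(0,t_1]\times\T .
\]
\end{lemma}

\begin{proof}
Constants in this proof may depend on $\eps$, but not on $m$ or $\ell$. By \eqref{lin},
\[
2R\,\mathcal LR=2Z|\nabla p|^2-2q\nabla p\cdot\nabla\psi-\vartheta|\nabla p|^2+mp\big(\vartheta-2|\nabla^2p|^2+2|\nabla R|^2\big).
\]
Since $R\nabla R=(\nabla^2p+\frac\vartheta2I)\nabla p$, we have $|\nabla R|^2\le|\nabla^2p|^2+\vartheta\Delta p+\vartheta^2/2$. The last bracket is therefore at most $2\vartheta Z/m-\vartheta(1-\vartheta)$, and
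\begin{equation}\label{LR}
\mathcal LR\le ZR+q|\nabla\psi|-\frac{\eps\vartheta\, mp}{2R}.
\end{equation}

We have $\Psi>0$ for small $t$. Suppose that $\Psi$ vanishes somewhere, and consider a zero with $t$ minimal. There $\mathcal L\Psi\le0$ and $0\le q=2\ell R-\ell^2H$. Consequently
\begin{equation}\label{atzero}
c\le H\le CR,\qquad q\le CR,\qquad qH\le R^2,
\end{equation}
where the last inequality is $(R-\ell H)^2\ge0$. Also $\eps/t^2\le H^2/\eps\le CRH$. By Lemma \ref{weight},
\[
\psi\,\partial_tH\ge-CRH,\qquad-2\nabla p\cdot\nabla H\ge-CR,\qquad-mp\Delta H\ge-C .
\]
Thus $\mathcal LH\ge-CRH$. Combining this with \eqref{lin} and \eqref{LR}, we find
\[
0\ge\mathcal L\Psi\ge-\ell^2ZH-CRH+\frac{c\,mp}{R}.
\]
Divide by $\ell^2H$ and use $pZ=\psi q-R^2+\vartheta p$, which is \eqref{pme}. This gives
\begin{equation}\label{contr}
\frac{R^2-\psi q}{p}+\frac{c\,mp}{R^2}\le CR .
\end{equation}
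Since $p\le C$ and $q\le CR$, it follows that $R\le C$.

If $p\ge\eps/(4\tau)$, then \eqref{contr} gives $cm\le C$. If $p<\eps/(4\tau)$, then $H\ge\psi+\eps/(2\tau)$ by Lemma \ref{weight}(2). In that case \eqref{atzero} yields $R^2-\psi q\ge R^2(1-\psi/H)\ge c$, and \eqref{contr} gives $1/p+mp\le C$. Both are impossible for large $m$.
\end{proof}

\begin{lemma}\label{lines}
Let $t'>0$ and let $x(t)$ move with constant velocity $e\ne0$. Then, as $m\to\infty$, uniformly on $[t',t_1]$,
\[
\frac{d}{dt}p_m(t,x(t))\ge\Big(\frac1\psi+\frac{b|e|^2}{4}\Big)p_m-\frac{\psi|e|^2}{4}-o(1).
\]
\end{lemma}

\begin{proof}
At each point choose $\ell^2=|e|^2/4+\vartheta p/H^2$ in Lemma \ref{HJ}. This is admissible for small $\eps$, since $H\ge\psi_-/2$. By the Cauchy--Schwarz inequality, $2\ell R\ge|e||\nabla p|+2\vartheta p/H$. Hence
\[
q+e\cdot\nabla p\ge\frac{\vartheta p}{H}-\frac{H|e|^2}4 .
\]
Now insert $H\le\psi-bp+\eps/t'+o(1)$, and use that $\eps$ is arbitrary.
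\end{proof}

\subsection{A maximum principle for the arrival time}

\begin{lemma}\label{touch}
Suppose that $f$ is smooth near $x_0$, that $a-f$ has a local minimum at $x_0$, and that $t_0:=a(x_0)\in(0,t_1)$. Then $\Delta f(x_0)+b(t_0)\le0$.
\end{lemma}

\begin{proof}
Assume that $\Delta f(x_0)+b(t_0)>0$. Note that $x_0\notin\overline K$.

\emph{Step 1: Reduction to $\nabla f(x_0)\ne0$.} By subtracting a small multiple of $|x-x_0|^2$ from $f$, we make the minimum strict and $\nabla^2f(x_0)$ invertible. Suppose $\nabla f(x_0)=0$. For small $y$, let $x_y$ minimize $a-f(\cdot-y)$ on a fixed small closed ball around $x_0$. Then $x_y\to x_0$ and $a(x_y)\to t_0$ as $y\to0$.

If $\nabla f(x_y-y)=0$ for all small $y$, then $x_y=x_0+y$. It follows that $a(x')\ge a(x)-C|x'-x|^2$ for all $x,x'$ near $x_0$. Thus $a$ is constant near $x_0$, contrary to Lemma \ref{limit}(3). We can therefore replace $(f,x_0)$ by $(f(\cdot-y),x_y)$ for some small $y$. After subtracting another small quadratic and adding a constant, we have
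\[
\nabla f(x_0)\neq0,\qquad f(x_0)=t_0,\qquad a>f\ \text{in a punctured neighborhood of }x_0 .
\]

\emph{Step 2: An upper bound for the pressure.} For $(t,x)$ near $(t_0,x_0)$, put
\[
d=t-f(x),\qquad n=\nabla f(x),\qquad\alpha=\frac{\psi(x)}{|n|^2},\qquad e=\frac{2n}{|n|^2}.
\]
If $d<0$, then $p_m(t,x)\to0$. If $d>0$, follow the line $(t+s,x+se)$. Along it,
\[
t+s-f(x+se)=d-s-\tfrac12s^2\,\nabla^2f(e,e)+O(s^3).
\]
This is negative at some $s_*=d-\frac12d^2\,\nabla^2f(e,e)+O(d^3)$, so $p_m\to0$ at that point of the line. Integrating Lemma \ref{lines} over $[0,s_*]$ gives
\begin{align*}
\limsup_{m\to\infty}p_m(t,x)&\le\int_0^{s_*}\Big(1-s\Big(\frac1\psi+\frac b{|n|^2}\Big)\Big)\frac{\psi+s\,e\cdot\nabla\psi}{|n|^2}\,ds+O(d^3)\\
&=\alpha d+\omega d^2+O(d^3),\qquad\omega=\frac{2n\cdot\nabla\alpha-1-b\alpha}{2|n|^2}.
\end{align*}
Here all coefficients are evaluated at $(t,x)$, and we used $e\cdot\nabla\alpha=e\cdot\nabla\psi/|n|^2-\alpha\nabla^2f(e,e)$.

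Choose constants $\omega_2>\omega_1>\omega(t_0,x_0)$ and set $U_i=\frac12\alpha d_+^2+\frac13\omega_id_+^3$. Integration in time gives $u\le U_1$ near $(t_0,x_0)$. The function $U_2$ is $C^{1,1}$, and on $\{d>0\}$,
\[
\Delta U_2=\psi+d\big(2\omega_2|n|^2-2n\cdot\nabla\alpha-\alpha\Delta f\big)+O(d^2).
\]
With $\omega$ in place of $\omega_2$, the bracket equals $-1-\alpha(b+\Delta f)$, which is less than $-1$ at $(t_0,x_0)$. Taking $\omega_2$ close to $\omega(t_0,x_0)$, we obtain $\Delta U_2\le(\psi-d)\one_{\{d>0\}}$ near $(t_0,x_0)$.

\emph{Step 3: Comparison.} Fix a small ball $O$ around $x_0$. For small $\delta>0$, we compare
\[
\tilde u=u(t_0+\delta)\qquad\text{and}\qquad W=(1-4\delta/\psi_-)\,U_2(t_0-\delta)\ge0 .
\]
Now let $d=t_0+\delta-f$, so that $|d|<\psi_-/2$ in $O$. Where $\tilde u>0$, Lemma \ref{limit}(2) gives
\[
\Delta\tilde u\ge\psi-d\ge(1-4\delta/\psi_-)(\psi-d+2\delta)\ge\Delta W .
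\]
At points of $\partial O$ where $\tilde u>0$, we have $d\ge a-f\ge c$, with $c$ independent of $\delta$. Since $\omega_2>\omega_1$, it follows that $\tilde u\le U_1(t_0+\delta)\le W$ at those points when $\delta$ is small. The maximum principle now gives $\tilde u\le W$ in $O$. But $W$ vanishes near $x_0$. Hence $a(x_0)\ge t_0+\delta$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{boundary}]
Suppose $\mu<\tau$, and let $x_0$ minimize $\Lambda a+v$. Then $x_0\notin\overline K$, $0<a(x_0)<t_1$, and $b(a(x_0))=\beta(v(x_0))$. For $f=-v/\Lambda$, \eqref{hv} gives
\[
\Delta f(x_0)+b(a(x_0))\ge(1-1/\Lambda)\,\beta(v(x_0))>0,
\]
which contradicts Lemma \ref{touch}. Therefore $\Lambda a\ge\tau-v$ on $\T$.

Fix $x\in\partial K$ and $\frac12<\kappa<1$. Write $g=g_K(x)$ and $\psi_0=\psi(x)$. Start at time $\delta^2$ from the point $x-\delta\nu$, and move with velocity $e=2g\nu/\psi_0$. At the start, $\liminf p_m\ge T_K(x-\delta\nu)=g\delta+o(\delta)$. By Lemma \ref{lines}, after the additional time $\kappa\psi_0\delta/g$ we still have $\liminf p_m\ge(1-\kappa)g\delta+o(\delta)>0$. The position is then $x'=x+(2\kappa-1)\delta\nu$. By Lemma \ref{limit}(1),
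\[
\Lambda\Big(\delta^2+\frac{\kappa\psi_0\delta}{g}\Big)\ge\Lambda a(x')\ge\tau-v(x')=-(2\kappa-1)\delta\,\partial_\nu v(x)+o(\delta).
\]
Let $\delta\to0$, $\kappa\to1$ and $\Lambda\to1$.
\end{proof}

\section{Monotonicity under dilation}\label{mono}
We return to the notation of Section \ref{prelim}.

\subsection{The sign of $J$}

\begin{lemma}\label{levels}
If $c\in(0,1)$ is a regular value of $w$, then $g_{K_c}|\nabla v|\le\psi_c$ on $\partial K_c$.
\end{lemma}

\begin{proof}
Let $\beta(\tau_c)=c$ and $\eps>0$. We have
\[
L_c\big((1+\eps)\psi_c+\eps\big)\ge\min(w,c)+\eps c .
\]
Put $v_*=\chi\min(v,\tau_c)+\kappa$ and $\psi_*=(1+\eps)\chi\psi_c+\eps$. We first choose $\kappa>0$ small in terms of $\eps$. We then choose a standard cutoff $\chi$ equal to $1$ on a sufficiently large ball. Since $v$, $\psi_c$ and their derivatives vanish at infinity, the pair $(v_*,\psi_*)$ satisfies \eqref{hv} and \eqref{hpsi} with $K=K_c$, $\tau=\tau_c+\kappa$ and $\sigma=\eps c/2$. Apply Proposition \ref{boundary} and let $\eps\to0$.
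\end{proof}

\begin{lemma}\label{Jpos}
We have $J(c_0)\ge0$ for every $c_0\in(0,1)$.
\end{lemma}

\begin{proof}
Put $f=(1-w)\one_{\{w\le c_0\}}$. For $c\in[c_0,1]$, define
\[
\chi_c=L_c^{-1}f\ge0,\qquad F(c)=\int f\psi_c .
\]
Here $L_c^{-1}f$ denotes the bounded solution, namely
\[
\chi_c=1-L_c^{-1}\big((1-w)\one_{\{c_0<w\le c\}}\big).
\]
It is harmonic in $K_c$ and depends continuously on $c$ in $L^\infty$. Thus $F(c)=\int\chi_c\min(w,c)$ is continuous. Integrating the equations for $\psi_{c_0}$ and $\psi$ gives $F(c_0)=\int\min(w,c_0)$ and $\int(1-w)\psi=\int w$. Hence
\[
J(c_0)=F(c_0)-F(1).
\]

For $c'>c$, applying $L_{c'}$ to $\psi_{c'}-\psi_c$ and pairing with $\chi_{c'}$ gives
\[
F(c')-F(c)=\int\chi_{c'}\Big(\min(w,c')-\min(w,c)-(1-w)\one_{\{c<w\le c'\}}\psi_c\Big).
\]
Let $c$ be a regular value. By the coarea formula and $|\nabla w|=(1-w)|\nabla v|$, the right derivative of $F$ at $c$ is
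\[
\int_{K_c}\chi_c-\int_{\partial K_c}\frac{\chi_c\psi_c}{|\nabla v|}
=\int_{\partial K_c}\chi_c\Big(g_{K_c}-\frac{\psi_c}{|\nabla v|}\Big)\le0 .
\]
We used Green's identity with $T_{K_c}$, and then Lemma \ref{levels}. Since $w$ is analytic and $\{w\ge c_0\}$ is compact, there are only finitely many critical values in $[c_0,1]$. Thus $F$ is nonincreasing.
\end{proof}

\subsection{Proof of Theorem \ref{main1}}

\begin{proof}[Proof of Theorem \ref{main1}]
It suffices to treat $\ell=1$. By Lemmas \ref{derivative} and \ref{Jpos}, we only need to show that $J(c)>0$ for $c$ near $1$.

Let $z_j$ be a zero of multiplicity $n_j$. Let $v_j,w_j$ belong to the radial solution with only this zero. Since there are other zeros, the maximum principle gives $w\ge w_j$ and $w\not\equiv w_j$. The smooth positive function $\psi^j=-\frac12(x-z_j)\cdot\nabla v_j$ satisfies $(-\Delta+1-w_j)\psi^j=w_j$ and $\psi^j(z_j)=n_j$. Hence
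\[
L(\psi-\psi^j)=(w-w_j)(1+\psi^j),
\]
and the strong maximum principle gives $\psi(z_j)>n_j$.

For $c$ near $1$, the set $K_c$ consists of one small component $K_c^j$ around each distinct zero. There $1-w$ is asymptotic to a positive multiple of $|x-z_j|^{2n_j}$. Its average over $K_c^j$ is therefore $(1+o(1))(1-c)/(n_j+1)$. Consequently
\[
J(c)=(1-c)\sum_j|K_c^j|\Big(\frac{\psi(z_j)-n_j}{n_j+1}+o(1)\Big)>0 .\qedhere
\]
\end{proof}

\section{Solutions near critical coupling}
We consider a sequence of solutions of degree $N$ with $E_\lambda\le E_0<\pi(N+2)$ and $\eps:=\lambda-1\downarrow0$. We suppress the index and pass to subsequences freely. In terms of
\[
\eta=D_+\phi,\qquad X=B-\frac w2,
\]
the equations \eqref{GL} read
\begin{equation}\label{first}
D_-\eta-\phi X=-\frac\eps2w\phi,\qquad\partial_+X-\bar\phi\eta=0 .
\end{equation}
They imply
\begin{equation}\label{scalar}
(-\Delta+\lambda)w=2|D\phi|^2+\lambda w^2,\qquad(-\Delta+|\phi|^2)X=\frac\eps2|\phi|^2w-|\eta|^2 .
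\end{equation}
We also use the stress tensor, which is divergence free:
\[
\Theta_{kl}=\Re(\overline{D_k\phi}\,D_l\phi)-\frac12\delta_{kl}\Big(|D\phi|^2-B^2+\frac\lambda4w^2\Big).
\]

\subsection{Decomposition into clusters}

\begin{lemma}\label{clusters}
There are points $y_1,\dots,y_M$ with diverging mutual distances such that the following holds. Around each $y_j$, the solutions converge in $C^\infty_{\rm loc}$, up to gauge, to a self-dual solution of positive degree. With $r(x)=\min_j|x-y_j|$ and $\kappa=9/10$,
\begin{equation}\label{decay}
w+|D\phi|\le Ce^{-\kappa r},\qquad|X|+|\nabla X|+|\eta|\le C\eps e^{-\kappa r}.
\end{equation}
Moreover, for complex $\zeta$ and real $Y$ in the covariant space $H^1$,
\begin{equation}\label{coercive}
\|(\zeta,Y)\|_{H^1}\le C\big(\|D_-\zeta-\phi Y\|_{L^2}+\|\partial_+Y-\bar\phi\zeta\|_{L^2}\big).
\end{equation}
\end{lemma}

\begin{proof}
In Coulomb gauges on balls, the energy bound, $|\phi|\le1$ and elliptic regularity give uniform $C^k$ bounds. Each unit ball centered in $\{w\ge\frac12\}$ therefore carries a definite amount of energy. Hence this set stays within bounded distance of finitely many of its points $y_j$, whose mutual distances diverge.

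The limit around $y_j$ is a nontrivial solution for $\lambda=1$, of some degree $N_j\ne0$. We have $\sum N_j=N$ and, by Theorem \ref{known}, $\pi\sum|N_j|\le E_0$. Thus every $N_j$ is positive. A limit around points with $r\to\infty$ has no zeros, so it is the vacuum. By Theorem \ref{known}, $\eta$ and $X$ tend to $0$ uniformly. Moreover, $w$, $B$ and $D\phi$ are eventually as small as we wish on $\{r\ge R\}$, if $R$ is large.

Integration by parts shows that the sum of the squares of the two norms on the right of \eqref{coercive} equals
\[
\int|D\zeta|^2+(B+|\phi|^2)|\zeta|^2+|\nabla Y|^2+|\phi|^2Y^2+2Y\Re(\bar\zeta\eta).
\]
Here $B+|\phi|^2\ge\frac12+X\ge\frac14$, and $|\phi|^2\ge\frac12$ outside $M$ balls of fixed radius. Poincar\'e's inequality and $\eta\to0$ give \eqref{coercive}. By \eqref{first} and elliptic regularity, $\eta$ and $X$ are then $O(\eps)$ in every covariant $C^k$ norm.

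For the decay, note that $(-\Delta+1)^{-1}$ and its gradient are bounded for the norms $\|e^{\kappa\min(r,k)}\,\cdot\,\|_{L^\infty}$, uniformly in $k$. This holds because $r$ is $1$-Lipschitz and $\kappa<1$. On $\{r\ge R\}$ we have $|\eta|\le C|\nabla X|$ and $|D\phi|\le C(|\nabla w|+|\nabla X|)$. By \eqref{scalar}, the pair $Y=(w,X)$ therefore satisfies
\[
|(-\Delta+1)Y|\le\delta\,(|Y|+|\nabla Y|)+C_\delta e^{-\kappa r}
\]
for any fixed $\delta>0$. Absorbing the first term and letting $k\to\infty$ gives the first bound in \eqref{decay}. The same inequality then holds for $Y=X/\eps$, which gives the second.
\end{proof}

\subsection{Exclusion of several clusters}

\begin{lemma}\label{one}
We have $M=1$.
\end{lemma}

\begin{proof}
Suppose $M\ge2$, and let $d=\min_{i\ne j}|y_i-y_j|\to\infty$. Let $e_{ij}$ be the common edge of the Voronoi cells of $y_i$ and $y_j$, with unit normal $n$ and unit tangent $t$. The flux of $\Theta$ through the boundary of each cell vanishes. Take its scalar product with the center of the cell and sum over the cells. Since $y_j-y_i$ is normal to $e_{ij}$, we obtain
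\begin{equation}\label{virial}
\sum_{i<j}|y_i-y_j|\int_{e_{ij}}\Theta_{nn}=0 .
\end{equation}

On the edges $r\ge d/2\to\infty$. By \eqref{GL}, $|\phi|^2|D_n\phi|^2=\frac14(\partial_nw)^2+(\partial_tB)^2$, and likewise with $n$ and $t$ exchanged. Put $Q_s(W)=(\partial_nW)^2-(\partial_tW)^2-sW^2$. Since $2B=w+2X$, \eqref{decay} gives
\begin{equation}\label{Tnn}
8\Theta_{nn}=Q_\lambda(w)-Q_1(2B)+O(\eps e^{-3\kappa r}),\qquad|\Theta_{nn}|\le C\eps e^{-2\kappa r}.
\end{equation}

For $s\in[1,\lambda]$, let $\Gamma_s$ be the decaying fundamental solution of $-\Delta+s$. Set $W_s=\Gamma_s*f$, where $f=2|D\phi|^2+\lambda w^2$. We have $0\le f\le Ce^{-2\kappa r}$, and $f$ has mass at least $c$ in the unit ball around each $y_j$. Hence $W_s\sim r^{-1/2}e^{-\sqrt s\,r}$ on the edges. By \eqref{scalar}, $w=W_\lambda$ and $(-\Delta+1)(2X)=\eps w+O(\eps e^{-2\kappa r})$. The resolvent identity $\eps\Gamma_1*\Gamma_\lambda=\Gamma_1-\Gamma_\lambda$ now gives
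\[
2B=W_1+O(\eps r^{-1/2}e^{-r}),
\]
with the same error for the gradient. Therefore
\begin{equation}\label{Tint}
8\Theta_{nn}=\int_1^\lambda\partial_s\big[Q_s(W_s)\big]\,ds+O(\eps r^{-1}e^{-2r}).
\end{equation}

Let $x\in e_{ij}$ with $r=r(x)\le d$. The probability measure $\Gamma_s(x-y)f(y)\,dy/W_s(x)$ is concentrated on $\{\,||x-y|-r|\le\sqrt r\,\}$, up to an error $O(e^{-c\sqrt r})$. The same error bound holds for the kernels differentiated in $x$ and $s$. The Bessel asymptotics of $\Gamma_s$ thus give
\[
\partial_sW_s=-\frac{r}{2\sqrt s}\big(W_s+o(W_s)\big),\qquad
\partial_s\nabla W_s=-\frac{r}{2\sqrt s}\big(\nabla W_s+o(W_s)\big).
\]
They also show that $-\nabla W_s/(\sqrt s\,W_s)$ is, up to $o(1)$, the mean of $(x-y)/|x-y|$ under this measure. The unit balls around $y_i$ and $y_j$ both have probability at least $c$. The two corresponding directions differ by $|y_i-y_j|/r\ge1$. Hence $|\nabla W_s|^2\le(1-c)sW_s^2$, and
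\[
\partial_s\big[Q_s(W_s)\big]=-\frac r{\sqrt s}\big(Q_s(W_s)+o(W_s^2)\big)\ge c\,e^{-2\sqrt s\,r}.
\]
The integral in \eqref{Tint} is thus at least $ce^{-2r}\min(\eps,1/r)$. It dominates the error, because $\min(r,1/\eps)\to\infty$. We conclude that
\[
\Theta_{nn}\ge\eps r^{-1}e^{-2r}\qquad\text{on every edge, wherever }r\le d .
\]

A unit segment at the midpoint of a closest pair therefore contributes at least $c\eps e^{-d}$ to \eqref{virial}, and the other parts with $r\le d$ contribute nonnegatively. On $e_{ij}$ we have $|y_i-y_j|\le2r$. By \eqref{Tnn}, the parts with $r>d$ contribute $O(\eps e^{-3d/2})$. This contradicts \eqref{virial}.
\end{proof}

\subsection{The limiting vortex}
In this subsection $w,v,L,\psi$ refer to the self-dual limit of the single cluster.

\begin{lemma}\label{radial}
All zeros of the limit coincide.
\end{lemma}

\begin{proof}
By Lemma \ref{clusters}, $(2\eta/\eps,2X/\eps)$ converges locally smoothly to a decaying pair $(\hat\eta,h)$. By \eqref{first} and \eqref{scalar},
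\begin{equation}\label{h}
Lh=w(1-w),\qquad\partial_+h=\bar\phi\hat\eta .
\end{equation}
Along the sequence, testing $\operatorname{div}\Theta=0$ with $x$ gives
\[
0=\int\operatorname{tr}\Theta=\int\Big(wX+X^2-\frac\eps4w^2\Big).
\]
Dividing by $\eps$ and using \eqref{decay}, we obtain in the limit
\[
\int w^2=2\int wh=2\int\psi\,Lh=2\int w(1-w)\psi .
\]
Thus the derivative \eqref{der} vanishes for $\Phi(w)=w^2$. The claim follows from Theorem \ref{main1}.
\end{proof}

We place the common zero at the origin and from now on write $r=|x|$. The functions $w$ and $h$ are radial. Since $1-w\sim r^{2N}$ near $0$, \eqref{h} gives
\begin{equation}\label{hzero}
h'=O(r^{2N+1}),\qquad\nabla^2h=O(r^{2N}),\qquad\hat\eta=O(r^{N+1}).
\end{equation}
Let $f_k$ be a positive decaying solution of $f''+f'/r=(k^2/r^2+1-w)f$. Near $0$ we have $f_0\sim|\log r|$ and $f_k\sim r^{-k}$ for $k\ge1$. We may take $f_1=\gamma:=-v'$. Finally, put
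\[
y=2w-1-h .
\]

\begin{lemma}\label{nondeg}
Let $\zeta=\sum_{k=1}^Nf_k(r)\Re(c_ke^{ik\theta})$. Suppose that a smooth function $Y\in H^1$ satisfies $LY=(1-w)y\zeta$, and that $\nabla Y=O(r^N)$ at the origin. Then $c_k=0$ for $2\le k\le N$.
\end{lemma}

\begin{proof}
Test the equation with $f_k\Re(c_ke^{ik\theta})$ on $\{r>\delta\}$. The boundary terms are $O(\delta^{N+1-k})$. Hence
\[
|c_k|^2I_k=0,\qquad I_k=\int_0^\infty(1-w)\,y\,f_k^2\,r\,dr .
\]
By \eqref{h} and \eqref{hzero}, this applies to $Y=\partial_1h$ and $\zeta=\gamma\cos\theta$. Therefore $I_1=0$. It remains to show that $I_k>0$ for $k\ge2$.

We first prove that $y$ changes sign only once. Put $P=\gamma^2+(1-w)/2$. From $\gamma'=-w-\gamma/r$ and $w'=-(1-w)\gamma$ we find
\[
Ly=2(1-w)(P-1),\qquad P'=\gamma\Big(\frac{1-w}2-2w-\frac{2\gamma}r\Big).
\]
If $P'(r)\ge0$, then $w\le\frac15$, $v<\frac14$ and $\gamma/r\le\frac14$ at $r$. Since $w$ and $\gamma/r$ decrease, we then have
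\[
\gamma(r)^2=2\int_r^\infty\gamma\Big(w+\frac\gamma{r'}\Big)dr'\le2v\Big(w+\frac\gamma r\Big)<\frac14,
\]
and so $P(r)<1$. Consequently, once $P\le1$, it stays at most $1$.

Since $L(1-h)=(1-w)^2$, we have $y(0)=1-h(0)>0$. Also $y(\infty)=-1$. If $y$ became positive again after its first zero $r_*$, it would have a nonpositive local minimum followed by a positive local maximum. The equation for $y$ would give $P\le1$ at the former and $P>1$ at the latter, which is impossible. Thus $y>0$ on $[0,r_*)$ and $y\le0$ on $[r_*,\infty)$.

For $k\ge2$, the Wronskian $r(f_k'f_1-f_kf_1')$ has derivative $(k^2-1)f_kf_1/r>0$ and vanishes at infinity. Hence $f_k/f_1$ is strictly decreasing. Normalizing $f_k(r_*)=f_1(r_*)$, we obtain
\[
I_k=\int_0^\infty(1-w)\,y\,(f_k^2-f_1^2)\,r\,dr>0 .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{main2}}

\begin{proof}[Proof of Theorem \ref{main2}]
If the theorem fails, there is a sequence as above in which no solution is a symmetric vortex. By Lemmas \ref{one} and \ref{radial}, after translations it converges to the symmetric self-dual $N$-vortex.

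\emph{Step 1: Three Jacobi fields.} For a Euclidean Killing field $Z$, define $\xi_Z=(\dot\phi,\dot A)$ by
\[
\dot\phi=Z\cdot D\phi+i\chi\phi,\qquad\dot A=B\,(-Z_2,Z_1)+\nabla\chi .
\]
This solves the linearization of \eqref{GL}. As $-\Delta+|\phi|^2$ is invertible, there is a unique $\chi\in H^2$ for which
\begin{equation}\label{gauge}
\operatorname{div}\dot A=\Im(\bar\phi\dot\phi).
\end{equation}
For constant $Z$, \eqref{GL} shows that $\chi=0$. We call these fields $\xi_Z$ the translation modes.

We claim that $Z\mapsto\xi_Z$ is injective. Suppose $\xi_Z=0$ with $Z\ne0$. Then $Z\cdot\nabla w=Z\cdot\nabla B=0$. Since $w$ decays and is not zero, $Z$ is a multiple of the rotation field $\partial_\theta$ about some point, and we may take $Z=\partial_\theta$. As $B$ is radial, we can choose a gauge with $A=\alpha(r)\nabla\theta$. Now $\dot A=0$ gives $\chi=\alpha-k$ for a constant $k$, and $\dot\phi=0$ gives $\partial_\theta\phi=ik\phi$. Thus $k=N$ and $\phi=f(r)e^{iN\theta}$. The function $f$ is the regular solution of a real linear ordinary differential equation, so it has constant phase. The solution is then a symmetric vortex, contrary to our assumption.

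We can therefore choose $\xi=\xi_Z$ with $\|\xi\|_{L^2}=1$ that is orthogonal to both translation modes.

\emph{Step 2: Passage to the limit.} The variations of $\eta$ and $X$ along $\xi$ are
\[
\dot\eta=D_+\dot\phi-i(\dot A_1+i\dot A_2)\phi,\qquad\dot X=\operatorname{curl}\dot A+\Re(\bar\phi\dot\phi).
\]
Linearizing \eqref{first} and using \eqref{decay}, we get
\begin{equation}\label{linfirst}
D_-\dot\eta-\phi\dot X=O(\eps|\xi|),\qquad\partial_+\dot X-\bar\phi\dot\eta=\overline{\dot\phi}\,\eta=O(\eps|\xi|).
\end{equation}
Hence $\|(\dot\eta,\dot X)\|_{H^1}\le C\eps$ by \eqref{coercive}. On the other hand, \eqref{gauge} and integration by parts give
\[
\int|\dot\eta|^2+\dot X^2=\int|D\dot\phi|^2+|\nabla\dot A|^2+\big(|\phi|^2+O(|B|+|D\phi|)\big)|\xi|^2 .
\]
By \eqref{decay}, $\xi$ is therefore bounded in $H^1$, and it keeps a definite part of its $L^2$ norm in a fixed ball.

By elliptic regularity, $\xi$, $2\dot\eta/\eps$ and $2\dot X/\eps$ converge locally smoothly. From now on $\phi$, $w$ and $\xi$ denote the limits, and $Y\in H^1$ denotes the limit of $2\dot X/\eps$. The field $\xi$ is nonzero and satisfies \eqref{gauge} and $\dot\eta=\dot X=0$. By \eqref{decay}, it is orthogonal to the translation modes of the limit.

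\emph{Step 3: The limit is a translation mode.} Put $\zeta=2\Re(\dot\phi/\phi)$. The equations $\dot\eta=\dot X=0$ imply that $L\zeta=0$ away from the origin. Near the origin, $\dot\phi/\phi$ is a smooth function divided by $(x_1+ix_2)^N$. Thus $\zeta=O(r^{-N})$, and its angular mean is bounded. Since $\zeta$ is square integrable at infinity, it has the form required in Lemma \ref{nondeg}.

The variation of $w$ is $-(1-w)\zeta$. Linearizing the second equation in \eqref{scalar}, multiplying by $2/\eps$ and passing to the limit, we obtain
\[
LY=(1-w)\,y\,\zeta .
\]
The second equation in \eqref{linfirst} and \eqref{hzero} give $\nabla Y=O(r^N)$. By Lemma \ref{nondeg}, $\zeta$ is a constant directional derivative of $v$.

Subtracting the corresponding translation mode from $\xi$, we obtain a field with $\dot\phi=i\chi\phi$ away from the origin, where $\chi$ is real. For this field $\dot\eta=0$ gives $\dot A=\nabla\chi$, so $\chi$ extends smoothly to the origin and belongs to $H^1$. Then \eqref{gauge} gives $L\chi=0$, and hence $\chi=0$. Thus $\xi$ is a translation mode. This is impossible, because $\xi$ is nonzero and orthogonal to the translation modes.
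\end{proof}

\end{document}
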